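\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\tH}{\widetilde{\mathrm H}}
\newcommand{\tW}{\widetilde W}
\newcommand{\hG}{\widehat\Gamma}
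\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A Segre--Manin theorem for cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth cubic fourfolds over any field of characteristic zero, possibly with an action of a finite group. We call such a cubic minimal if it has no nonzero invariant primitive algebraic class. We prove that a minimal cubic fourfold is irrational, and that every smooth cubic fourfold birational to it is isomorphic to it. For minimal cubics, birationality is also equivalent to Fourier--Mukai partnership and to birationality of the Fano varieties of lines. More generally, the Mukai lattice of a cubic fourfold, with its Galois and group actions, is a birational invariant unless it is the Mukai lattice of a K3 surface over the ground field. The proof shows that Iritani's decomposition of the quantum cohomology of a blow-up preserves convergence, and that it induces Orlov's decomposition on Stokes data. As an application we write down infinitely many smooth cubic fourfolds over $\Q$ that are stably rational, irrational and pairwise non-birational over $\Q$.
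\end{abstract}

\maketitle

\section{Introduction}\label{sIntro}

Which structures attached to a smooth cubic fourfold $X$ determine its birational type? Two candidates have been studied closely: the Kuznetsov component $\cA_X\subset \mathrm D^b(X)$ and the Fano variety of lines $F(X)$.

\begin{conjecture}[Huybrechts \cite{Huy}; Brooke--Frei--Marquand \cite{BFM}]\label{conj}
Smooth complex cubic fourfolds $X$ and $Y$ are birational if $\cA_X\simeq\cA_Y$, respectively if $F(X)$ and $F(Y)$ are birational.
\end{conjecture}

B\"ohning, von Bothmer and Marquand \cite{BBM} used Gale duality to give explicit pairs satisfying both predictions, and asked what remains true in the presence of a group action.

Over $\C$ the picture has since changed. A very general cubic fourfold is irrational \cite{KKPY}. Integral refinements of this obstruction relate the transcendental lattice of a rational cubic to that of a K3 surface \cite{OAI,Gue}. Both parts of Conjecture \ref{conj} fail for examples of Baji; see \cite[\S3]{JS}. In the other direction, birational cubics with nongeometric Kuznetsov components are Fourier--Mukai partners \cite[Thm.~7]{JS}.

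The lattice that these arguments recover is the transcendental one. Over a nonclosed field, or with a group action, an essential part of the information lies in the lattice of algebraic classes. For cubic surfaces that lattice is all there is, and the classical theorems of Segre and Manin say that cubic surfaces of Picard rank one are irrational, and birational only if isomorphic \cite{Man}. Our purpose is to prove the corresponding theorem in dimension four.

Let $k$ be a field of characteristic zero and $G$ a finite group, possibly trivial. A \emph{$G$-variety} is a smooth projective $k$-variety on which $G$ acts by $k$-automorphisms. Maps between $G$-varieties are defined over $k$.

\begin{definition}
A $G$-cubic fourfold $X\subset\bP^5_k$ is \emph{minimal} if every numerical class of codimension two cycles on $X_{\bar k}$ fixed by $G\times\Gal(\bar k/k)$ is a multiple of $h^2$, the square of the hyperplane class.
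\end{definition}

\begin{theorem}\label{tMain}
Let $X$ be a minimal $G$-cubic fourfold over $k$. Then $X$ is not $G$-birational to $\bP^4_k$, for any regular action of $G$ on $\bP^4_k$. For every $G$-cubic fourfold $Y$ over $k$ the following are equivalent:
\begin{enumerate}
\item $X$ and $Y$ are $G$-birational;
\item $X$ and $Y$ are $G$-isomorphic;
\item there is a Fourier--Mukai equivalence $\cA_X\simeq\cA_Y$ over $k$ whose kernel is $G$-invariant up to isomorphism;
\item $F(X)$ and $F(Y)$ are $G$-birational.
\end{enumerate}
\end{theorem}

There is no generality assumption, and $X_{\bar k}$ may be rational. Thus for minimal cubics the equivariant and arithmetic versions of Conjecture \ref{conj} hold, and so do their converses. Theorem \ref{tMain} follows from a statement about all cubic fourfolds. We write $\tH$ for the Mukai lattice with its Hodge structure, its $G$-action and its $\ell$-adic Galois action.

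\begin{theorem}\label{tMukai}
Let $X,Y$ be $G$-cubic fourfolds over a field $k\subset\C$.
\begin{enumerate}
\item If $X$ and $Y$ are $G$-birational, then $\tH(X)\simeq\tH(Y)$, or there are K3 surfaces $S,S'$ over $k$ with $G$-actions such that $\tH(X)\simeq\tH(S)$ and $\tH(Y)\simeq\tH(S')$.
\item If $X$ is $G$-birational to $\bP^4_k$, then $\tH(X)\simeq\tH(S)$ for such a K3 surface $S$.
\end{enumerate}
\end{theorem}

For $k=\C$ and trivial $G$, both theorems follow from the results quoted above. The new content concerns all other $(k,G)$. Combining Theorem \ref{tMain} with a construction of Tschinkel and Zhang \cite{TZ} gives the following.

\begin{corollary}\label{cStable}
For each prime $p\geq5$, the smooth cubic fourfold
\[
X_p:\quad p\,x_0^3+(x_4-2x_3)x_1^2+3(x_4+2x_3)x_2^2+3x_3^2x_4-x_4^3+x_5^3=0
\]
is stably rational but not rational over $\Q$. No two of the $X_p$ are birational over $\Q$.
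\end{corollary}

We know of no earlier smooth cubic fourfolds, over any field, that were shown to be stably rational and irrational.

The proof uses the atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. The idea of restricting quantum cohomology to parameters fixed by a group of symmetries is theirs; for finite groups see \cite{CKK,Fay}. Their atoms are formal objects and carry no lattice. To apply the Torelli theorem we construct atoms as subquotients of topological K-theory, cut out by the growth of flat sections of the quantum connection.

This requires an analytic and integral form of Iritani's blow-up theorem \cite{IriB}, which is Theorem \ref{tBlowup} below. Such a statement was conjectured by Iritani \cite{IriG}, who proved a toric case \cite{IriT}. The asymptotics along the exceptional curve class were studied with Meijer $G$-functions by Shen and Shoemaker \cite{ShSh}, and Lemma \ref{lAsymp} follows their method.

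The paper is organised as follows. Section \ref{sLattices} fixes the lattices we use. In Section \ref{sStokes} we define integral atoms. Section \ref{sConv} proves that the blow-up decomposition preserves convergence, and Section \ref{sOrlov} identifies its effect on lattices. In Section \ref{sCubics} we compute the atoms of surfaces and of cubic fourfolds and prove Theorems \ref{tMain} and \ref{tMukai}. Section \ref{sExamples} treats diagonal cubics, Gale dual cubics and Corollary \ref{cStable}.

\section{Lattices with symmetries}\label{sLattices}

Until the proof of Theorem \ref{tMain} we assume $k\subset\bar k\subset\C$, and we fix a prime $\ell$. Varieties are equidimensional but need not be geometrically connected.

For a $G$-variety $W$ put $H(W)=\bigoplus_i H^{2i}(W_\C,\Q(i))$, a Hodge structure of weight zero. A class in $H^{2i}$ has \emph{degree} $i$, and we identify $\Q(i)$ with $\Q$ as a vector space. Let $K(W)\subset H(W)$ be the image of topological K-theory under the Chern character. The Euler form
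\[
\chi(a,b)=\int_W a^\vee\, b\,\mathrm{td}(W)
\]
is unimodular on $K(W)$ by Poincar\'e duality. It need not be symmetric.

Each argument involves finitely many varieties. Let $\bG$ be the smallest $\Q$-algebraic group of linear automorphisms of the sum of their spaces $H(W)$ that contains $G$, the Hodge circle over $\R$, and the image of $\Gal(\bar k/k)$ over $\Q_\ell$. A rational linear map commutes with $\bG$ exactly when it is a morphism of Hodge structures commuting with $G$ and with the Galois action.

The group $\bG$ preserves degrees, cup products and Chern classes. It acts on curve classes through a finite quotient. It preserves the collection of Gromov--Witten invariants, since these come from algebraic cycles compatible with $G$ and with Galois conjugation. Every $W$ has a $\bG$-invariant ample class.

A \emph{$\bG$-lattice} is a lattice with a bilinear form $\chi$ and a $\chi$-preserving action of $\bG$ on its rational span. The Mukai lattice of a K3 surface is the $\bG$-lattice $\tH(S)=K(S)$. That of a cubic fourfold is
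\[
\tH(X)=\{a\in K(X):\chi(\cO(i),a)=0\text{ for }i=0,1,2\}.
\]
By \cite[\S2]{AT}, $\chi$ is symmetric, even and unimodular of signature $(20,4)$ on $\tH(X)$. The polynomials in $h$ that lie in $\tH(X)$ form a sublattice $A_2(-1)$, and
\begin{equation}\label{ePrim}
A_2(-1)^\perp=H^4(X_\C,\Z(2))_{\mathrm{prim}}.
\end{equation}
Hodge classes on $X$ are algebraic \cite{Zuc}. Hence \emph{$X$ is minimal if and only if $\tH(X)^\bG$ has rank two}.

Call a sublattice \emph{admissible} if $\chi$ is unimodular on it. If $A\subset B$ are admissible, we give $B/A$ the form of the complement $\{b\in B:\chi(b,A)=0\}$. An intermediate lattice $A\subset A'\subset B$ is admissible if and only if $A'/A$ is admissible in $B/A$, and forming these subquotients is transitive.

\begin{lemma}\label{lMutation}
Let $K=\bigoplus K_i$ be unimodular and semiorthogonal, that is, $\chi(K_i,K_j)=0$ for $i>j$. Then every partial sum $K_I$ is admissible, and $K_j\to K_{I\cup\{j\}}/K_I$ is an isometry for $j\notin I$.
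\end{lemma}

\begin{proof}
The Gram matrix is block triangular, which gives the first claim. For $a\in K_j$ choose $b\in\bigoplus_{i\in I,\,i>j}K_i$ with $\chi(a+b,K_i)=0$ for all $i\in I$ with $i>j$. The same vanishing is automatic for $i<j$. For two such lifts we get $\chi(a+b,a'+b')=\chi(a+b,a')=\chi(a,a')$.
\end{proof}

\section{Stokes filtrations and integral atoms}\label{sStokes}

Write $\tau\in H(W)_\C$ as $\tau_0+\tau_1+\tau'$, with parts of degree $0$, $1$ and $\geq2$. Let $U(W)$ be the set of points in a neighbourhood of which
\[
\sum_{\beta\neq0}\sum_{n\geq0}|P_{\beta,n}(\tau')|\,e^{\re\tau_1\cdot\beta},
\qquad P_{\beta,n}(\tau')=\frac1{n!}\langle\tau',\dots,\tau'\rangle_{0,n,\beta},
\]
is bounded. The quantum product $\star_\tau$ is holomorphic on $U(W)$. We call $W$ \emph{convergent} if $U(W)\neq\emptyset$.

\begin{lemma}\label{lDomain}
Let $\omega$ be an integral ample class on $W$.
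\begin{enumerate}
\item If $W$ is convergent, the intersection of $U(W)$ with any linear subspace containing $\omega$ is nonempty and connected.
\item Fix $\tau^\circ\in H(W)_\C$. The quantum product at $\tau^\circ+x+\omega\log t$ is a formal power series in $(t,x)$. It converges if and only if $W$ is convergent, and then these points lie in $U(W)$ for small $(t,x)$ with $t\neq0$.
\item Part (2) also holds for a blow-up $p\colon\tW\to W$ with smooth centre, at the points $x+p^*\omega\log t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the elementary fact that a Laurent polynomial of degree $D$, bounded by $1$ on a fixed open set, has coefficients bounded by $C^{D+1}$. Here and below $C$ denotes varying constants.

Put $m=\omega\cdot\beta$. Effective classes $\beta$ have size $O(m)$, and the dimension constraint gives $n=O(m)$ whenever $P_{\beta,n}\neq0$. So convergence of $W$, and convergence of the series in (2), are each equivalent to a bound $C^m$ on the coefficients of all $P_{\beta,n}$. Given this bound, any compact set translated by $-R\omega$ lies in $U(W)$ for $R\gg0$. Also $U(W)$ is stable under translation by $-R\omega$ for all $R\geq0$. This proves (1) and (2).

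For (3) put $m=p^*\omega\cdot\beta$. Since $c_1(\tW)$ is $p$-ample, the dimension constraint shows that $\beta$ has size $O(m+n+1)$ whenever $P_{\beta,n}\neq0$. Both kinds of convergence are then equivalent to a bound $C^{m+n+1}$ on the coefficients. This bound gives absolute convergence for small $(t,x)$.
\end{proof}

On $U(W)$ we have the quantum connection
\begin{equation}\label{eConn}
\nabla_\phi=\partial_\phi+z^{-1}\phi\star_\tau,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}\mathcal E\star_\tau+\mu .
\end{equation}
Here $\mathcal E=c_1(W)+(1-\deg)\tau$ and $\mu=\deg-\frac12\dim W$. By the \emph{eigenvalues} at $\tau$ we mean those of $\mathcal E\star_\tau$.

Let $L(\tau,z)$ be Givental's fundamental solution, whose classical term is $e^{-\tau/z}$. It solves the first equation in \eqref{eConn}, which is regular singular in the Novikov variables, so it converges along with the product. For $a\in H(W)_\C$ put $\hat a=(2\pi\ii)^{\deg}a$ and
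\[
s_\tau(a)=L(\tau,z)\,z^{-\mu}z^{c_1(W)}\,\hG_W\,\hat a ,
\]
where $\hG_W$ is the Gamma class. These are all the flat sections, and
\begin{equation}\label{ePair}
\bigl(s_\tau(a)(e^{-\pi\ii}z),\,s_\tau(b)(z)\bigr)=(2\pi)^{\dim W}\chi(a,b)
\end{equation}
for the Poincar\'e pairing; see \cite{IriI,GGI}.

For $\theta\in\R$ define the growth rate and the \emph{Stokes filtration} by
\[
g_\theta(a)=\limsup_{\varrho\to0}\varrho\log\|s_\tau(a)(\varrho e^{\ii\theta})\|,
\qquad F^\theta_c=\{a:g_\theta(a)\leq c\}.
\]
In the variable $1/\varrho$ the differential equation has asymptotically constant coefficients. By Perron's theorem \cite[Ch.~IV]{Cop}, the filtration jumps exactly at the numbers $c_\theta(u)=-\re(ue^{-\ii\theta})$, where $u$ runs over the eigenvalues with their multiplicities. By \eqref{eConn} and Gronwall's inequality, $g_\theta(a)$ is locally Lipschitz in $(\tau,\theta)$, uniformly in $a\neq0$. Hence:
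\begin{equation}\label{eLocConst}
\text{$F^\theta_c$ is locally constant in $(\tau,\theta)$ as long as $c$ avoids the numbers $c_\theta(u)$.}
\end{equation}

Call $\theta$ \emph{generic} if $c_\theta$ separates the distinct eigenvalues. Call $(\tau,\theta)$ \emph{integral} if every $F^\theta_c$ is spanned by an admissible sublattice of $K(W)$. In that case the filtration has graded pieces which are unimodular lattices.

\begin{lemma}\label{lRotate}
If $(\tau,\theta)$ is integral for one generic $\theta$, it is integral for all $\theta$. The graded piece belonging to an eigenvalue $u$ is independent of the generic direction up to isometry. If $\tau$ is $\bG$-invariant, these are isometries of $\bG$-lattices.
\end{lemma}

\begin{proof}
Put $c=c_\theta(u)$ and
\[
K_u=\{a\in K(W)\cap F^\theta_c:\chi(a,F^\theta_{<c})=0\}.
\]
Then $K(W)=\bigoplus K_u$ is semiorthogonal. By \eqref{ePair} and a dimension count, $F^{\theta-\pi}_{-c}$ is the left orthogonal of $F^\theta_{<c}$. So for $0\neq a\in K_u$, the function $g(\vartheta)=g_\vartheta(a)$ satisfies $g(\theta)=c$ and $g(\theta-\pi)\leq-c$.

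This function is a Phragm\'en--Lindel\"of indicator, so $g''+g$ is a nonnegative measure. Integration by parts gives
\[
\int_{\theta-\pi}^{\theta}\sin(\theta-\vartheta)\,(g''+g)\,d\vartheta=g(\theta)+g(\theta-\pi)\leq0 .
\]
Thus $g''+g=0$ on the open interval, and $g(\vartheta)=c_\vartheta(u')$ there for a fixed $u'\in\C$. This $u'$ must be an eigenvalue, and $u'=u$ because $\theta$ is generic.

It follows that for $\vartheta\in[\theta-\pi,\theta]$ every step of $F^\vartheta$ is spanned by a partial sum of the $K_u$. Lemma \ref{lMutation} gives the claims on this interval. Right orthogonals handle $[\theta,\theta+\pi]$ in the same way, and we iterate. If $\tau$ is invariant, then $s_\tau$ commutes with $\bG$, so all these subspaces are $\bG$-stable.
\end{proof}

\begin{definition}
We call $W$ \emph{good} if it is convergent and all $(\tau,\theta)\in U(W)\times\R$ are integral.
\end{definition}

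Call $\tau\in U(W)$ \emph{generic} if the number of distinct eigenvalues is maximal. Such points form the complement of a proper analytic subset, which is connected. By \eqref{eLocConst} and Lemma \ref{lRotate}, integrality propagates along this set. It also passes to nongeneric points, where the filtration is a coarsening of nearby ones. So \emph{a convergent $W$ is good as soon as one generic pair $(\tau,\theta)$ is integral}. Goodness depends only on $W_\C$ and is invariant under smooth projective deformation.

The same argument on the connected set $U(W)^\bG$ of invariant points shows that the following definition is independent of choices.

\begin{definition}
Let $W$ be good. Choose $\tau\in U(W)^\bG$ with as many distinct eigenvalues as possible on $U(W)^\bG$, and a generic $\theta$. The \emph{atoms} of $W$ are the graded pieces of the Stokes filtration. We write $\At(W)$ for their sum in the free abelian group on isomorphism classes of $\bG$-lattices.
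\end{definition}

Everything also makes sense with $\bG$ replaced by the trivial group. We then speak of \emph{absolute atoms}.

\section{Convergence of the blow-up decomposition}\label{sConv}

Let $p\colon\tW\to W$ be the blow-up of a smooth $G$-stable subvariety $Z$ of pure codimension $r\geq2$, with normal bundle $N$. Let $j\colon E\to\tW$ be the exceptional divisor and $\pi\colon E\to Z$ the projection. Fix an invariant integral ample class $\omega$ on $W$.

Let $I$ consist of a symbol $\bullet$ and the $r-1$ integers $m$ with $1-r<2m+1\leq r-1$. For $i\in I$ we define a variety $V_i$, maps $\Phi_i\colon K(V_i)\to K(\tW)$ and $e_i\colon H(V_i)\to H(\tW)$, a number $u_i$ and a class $h_i$. For $i=\bullet$ we take
\[
V_\bullet=W,\qquad \Phi_\bullet=p^*,\qquad e_\bullet=p^*,\qquad u_\bullet=0,\qquad h_\bullet=0 .
\]
For an integer $m$ we take $V_m=Z$ and
\begin{gather*}
\Phi_m(v)=j_*(\pi^*v\otimes\cO_E(m)),\qquad e_m(\gamma)=j_*\pi^*\gamma,\\
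u_m=(r-1)e^{-\pi\ii(2m+1)/(r-1)},\qquad h_m=\frac{\pi\ii(2m+1)}{r-1}\,c_1(N).
\end{gather*}
The push-forward is K-theoretic in $\Phi_m$ and cohomological in $e_m$. By Orlov's theorem \cite{Orl}, the $\Phi_i$ are isometric embeddings of $\bG$-lattices and
\begin{equation}\label{eOrlov}
K(\tW)=\bigoplus_{i\in I}\Phi_iK(V_i)
\end{equation}
is semiorthogonal, with $\bullet$ placed between $-1$ and $0$.

\begin{theorem}[{Iritani \cite[Thms.~1.1, 5.18]{IriB}, \cite{IriN}}]\label{tIritani}
Let $x$ be the coordinate on $H(\tW)_\C$. There are formal series $f_i\in H(V_i)_\C[[t,x]]$ and $\Psi_i\in\mathrm{Hom}(H(\tW),H(V_i))_\C[[t,x,z]]$ with the following properties.
\begin{enumerate}
\item The Jacobian of $f=(f_i)$ with respect to $x$ is invertible at the origin, and $f$ is $\bG$-equivariant.
\item $\Psi=(\Psi_i)$ is an isomorphism, in the variables $t,x,z$, from the quantum connection of $\tW$ at $x+p^*\omega\log t$ to the direct sum of those of the $V_i$ at $f_i+\omega\log t$. It satisfies $(\Psi(z)a,\Psi(-z)b)=(a,b)$.
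\item Denote values at $t=x=0$ by $\circ$. Then $f_i^\circ-u_i-h_i$ has only terms of degree $\geq2$. For homogeneous $\gamma\in H(V_i)$,
\[
\Psi_i^\circ(e_i\gamma)=C_i\,(\gamma+\text{terms of higher total degree}),
\]
where $C_i\neq0$ is a constant and $z$ has degree one.
\end{enumerate}
\end{theorem}

Let us explain how this is read off from the sources. We have restricted to even cohomology and specialised Iritani's variables to $Q^d=t^{\omega\cdot d}$ and $\mathfrak q=1$, as homogeneity allows. Part (3) is items (a), (b), (d), (e) of \cite[\S2]{IriN}. Iritani's index runs from $0$ to $r-2$. Changing it by $r-1$ changes $h_m$ by $2\pi\ii\,c_1(N)$, which does not affect the connection. The centre need only have pure codimension, as in \cite[\S4.2]{KKPY}: each component of $Z$ is a separate fixed component in Iritani's construction and contributes its own $r-1$ summands.

Equivariance is proved in \cite[\S3]{IriN} for the Hodge group; see also \cite[Thm.~5.2]{Fay}. That proof applies to $\bG$ unchanged. The initial values $f^\circ,\Psi^\circ$ are built from pull-backs, push-forwards and Chern classes of $N$, and they determine $f,\Psi$ uniquely in terms of Gromov--Witten invariants.

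Call a series $\sum F_nz^n$ \emph{Gevrey} if $|F_n|\leq C^{n+1}n!$. If the $F_n$ depend on $(t,x)$, we require them to converge and satisfy this bound on a fixed polydisc. The next estimate is in the spirit of \cite{IriC}.

\begin{proposition}\label{pConv}
The variety $\tW$ is convergent if and only if $W$ and $Z$ are. In that case $f$ converges and $\Psi$ is Gevrey.
\end{proposition}

\begin{proof}
At the origin, the $z$-connection of $V_i$ has the fundamental solution $e^{-f_i^\circ/z}z^{-\mu}z^{c_1}$. So it is a regular singular connection twisted by $e^{-u_i/z}$. Hence $\Psi^\circ$ and its inverse are formal solutions of meromorphic linear systems whose only slopes are $0$ and $1$. Such solutions are Gevrey \cite{Ram}.

Suppose that $\tW$ is convergent. Along $D=t\partial_t+\sum x_a\partial_{x_a}$, the two connections in Theorem \ref{tIritani} have the form $D+z^{-1}\widetilde A$ and $D+z^{-1}B$. Both $\widetilde A$ and $B$ are independent of $z$, and $\widetilde A$ converges by Lemma \ref{lDomain}. Put $P=\Psi(\Psi^\circ)^{-1}$ and $A=\Psi^\circ\widetilde A(\Psi^\circ)^{-1}$. Then
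\[
zDP+BP-PA=0 .
\]
Expand by total degree in $(t,x)$. We have $P_0=1$, and $A_0=B_0$ is cup product with $\omega$. Choose $c\geq1$ with $(\ad B_0)^c=0$. In degree $m\geq1$ the equation reads
\[
(mz+\ad B_0)P_m+B_m=R_m,\qquad R_m=A_m+\sum_{0<l<m}(P_{m-l}A_l-B_lP_{m-l}).
\]
Using a second index for the coefficient of $z^n$, we obtain
\begin{equation}\label{eRec}
P_{m,n}=\sum_{a=1}^c m^{-a}(-\ad B_0)^{a-1}R_{m,n+a},\qquad B_m=R_{m,0}-[B_0,P_{m,0}].
\end{equation}

For a matrix polynomial in $(t,x)$, let $|\cdot|$ be the sum of the operator norms of its coefficients. Define
\[
\Bigl\|\sum_n F_nz^n\Bigr\|_m=\sum_n w_{m,n}|F_n|,\qquad w_{m,n}=\varrho^n\frac{(cm)!}{(cm+n)!}.
\]
These norms are submultiplicative and decrease with $m$. For small $\varrho>0$ we have $\alpha_m:=\|A_m\|_0\leq C^m$ for all $m\geq1$. For $1\leq a\leq c$, the ratio $w_{m,n}/w_{m-1,n+a}$ is largest at $n=0$, where it is at most $(cm/\varrho)^a$. The factors $m^{-a}$ in \eqref{eRec} absorb this growth, so
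\[
\nu_m:=\|P_m\|_m+|B_m|\leq C\|R_m\|_{m-1}\leq C\Bigl(\alpha_m+\sum_{0<l<m}\nu_{m-l}(\alpha_l+\nu_l)\Bigr).
\]
Put $\alpha(s)=\sum_{m\geq1}\alpha_ms^m$. The series $\sum\nu_ms^m$ is majorised by the solution of $\nu=C(\alpha+\nu\alpha+\nu^2)$ with $\nu(0)=0$, which is analytic. Thus $\nu_m\leq C^m$ and
\[
|P_{m,n}|\leq C^m\,2^{cm+n}\varrho^{-n}\,n! .
\]

So $\Psi$ is Gevrey, and in particular $\Psi|_{z=0}$ converges. It conjugates convergent operators into quantum multiplication by $\partial_{x_a}f$ and by $\omega+t\partial_tf$. Applying these to the unit shows that $f$ converges. Since its Jacobian is invertible, the products of the $V_i$ converge too. By Lemma \ref{lDomain}, $W$ and $Z$ are convergent.

For the converse, use $(t,f-f^\circ)$ as coordinates and apply the same argument to $\Psi^{-1}$.
\end{proof}

\section{Comparison with Orlov's decomposition}\label{sOrlov}

We keep the notation of Section \ref{sConv}. This section proves the following result, in any dimension.

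\begin{theorem}\label{tBlowup}
The variety $\tW$ is good if and only if $W$ and $Z$ are good. In that case
\[
\At(\tW)=\At(W)+(r-1)\At(Z),
\]
and the same holds for absolute atoms.
\end{theorem}

By Proposition \ref{pConv} we may assume that all three varieties are convergent. Write $b=(t,x)$. By the divisor equation, the flat sections of $\tW$ at $x+p^*\omega\log t$ have the form
\begin{equation}\label{eFrames}
s(a)=\bar s_b(t^{-\omega/2\pi\ii}a),
\end{equation}
where $\bar s_b$ is holomorphic at $b=0$. The same holds for each $V_i$ at $f_i+\omega\log t$. Denote the values at $b=0$ by $s^\circ$ and $s_i^\circ$. Thus
\[
s_i^\circ(v)=e^{-f_i^\circ/z}z^{-\mu}z^{c_1(V_i)}\hG_{V_i}\hat v .
\]
Fix a small $\theta\neq0$, so that the numbers $c_i=c_\theta(u_i)$ are distinct. All asymptotics are for $z\to0$ on the ray $\arg z=\theta$. They are uniform under small changes of $\theta$.

\begin{lemma}\label{lAsymp}
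Let $v,\gamma\in H(V_i)_\C$, with $\gamma$ homogeneous. Up to a nonzero constant depending only on $i$,
\begin{equation}\label{eLeading}
\bigl(s^\circ(\Phi_iv),e_i\gamma\bigr)=e^{-u_i/z}\,z^{\deg\gamma-\frac12\dim V_i}\Bigl(\int_{V_i}\gamma\,z^{c_1(V_i)}e^{-h_i}\,\hG_{V_i}\hat v+o(1)\Bigr).
\end{equation}
Moreover $(s^\circ(\Phi_iv),e_l\gamma')=O(|e^{-u_i/z}|\,|z|^{-C})$ for all $l\in I$ and $\gamma'\in H(V_l)$.
\end{lemma}

\begin{proof}
Let $\xi=-[E]$, and let $\delta_1,\dots,\delta_r$ be the Chern roots of $N$. We read an expression $-\xi\,\varphi(\xi,\delta)$ on $\tW$ as $j_*\varphi(\xi,\delta)$. The cokernel of $T_{\tW}\to p^*T_W$ is $j_*(\pi^*N/\cO_E(-1))$, so Riemann--Roch gives
\[
\hG_{\tW}=p^*\hG_W\cdot\Gamma(1-\xi)\prod_l\frac{\Gamma(1+\xi+\delta_l)}{\Gamma(1+\delta_l)} .
\]

At $b=0$ only curves in the fibres of $\pi$ contribute. Their invariants are those of the projective bundle $E$ twisted by $\cO_E(-1)$. They are linear over $H(Z)$ and are computed by the mirror theorem \cite{Bro,CG}; see \cite[\S\S3--4]{ShSh}. The mirror map is trivial because $r\geq2$. With $D_d=\prod_{c=1}^d\prod_l(\xi+\delta_l+cz)$, the $J$-function and the divisor equation give
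\begin{align*}
L(z)^{-1}p^*\alpha&=p^*\alpha\sum_{d\geq0}D_d^{-1}\prod_{c=0}^{d-1}(-\xi-cz),\\
L(z)^{-1}j_*\pi^*\gamma&=j_*\Bigl(\pi^*\gamma\sum_{d\geq0}D_d^{-1}\prod_{c=1}^{d}(-\xi-cz)\Bigr).
\end{align*}

Since $L(z)$ is adjoint to $L(-z)^{-1}$, we have
\[
(s^\circ(a),\phi)=\bigl(\hG_{\tW}\hat a,\;z^{c_1(\tW)}z^\mu L(-z)^{-1}\phi\bigr).
\]
Put $y=z^{1-r}$, so that $z^{c_1(\tW)}=z^{p^*c_1(W)}y^{-\xi}$. We also have
\[
\widehat{\Phi_mv}=j_*\Bigl(\pi^*\hat v\;e^{2\pi\ii m\xi}\,\frac{1-e^{2\pi\ii\xi}}{-\xi}\Bigr).
\]
We compute $\pi_*\varphi(\xi)$ as the sum of the residues of $\varphi(\xi)/\prod_l(\xi+\delta_l)$ at the points $-\delta_l$, and we substitute $w=\xi-d$ in the $d$-th term. To state the result, put
\[
\cR[\varphi]=\sum_{\re w<1/2}\operatorname{Res}\ \varphi(w)\,y^{-w}\prod_l\Gamma(w+\delta_l).
\]
This is evaluated for small complex $\delta_l$ and then expanded as a symmetric power series. Put also
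\[
\Theta=z^{c_1(W)}|_Z\cdot\hG_Z,\qquad \epsilon_m(w)=(1-e^{2\pi\ii w})e^{2\pi\ii mw}.
\]
Omitting the factor $z^{\deg\phi-\frac12\dim W}$, the pairings $(s^\circ(a),\phi)$ are as follows:
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|l}
a&\phi&\text{pairing}\\ \hline
p^*v&p^*\alpha&\int_W\alpha\,z^{c_1(W)}\hG_W\hat v+\int_Z\alpha\,\Theta\,\hat v\;\cR[\Gamma(-w)]\\
p^*v&j_*\pi^*\gamma&\int_Z\gamma\,\Theta\,\hat v\;\cR[\Gamma(1-w)]\\
\Phi_mv&p^*\alpha&\int_Z\alpha\,\Theta\,\hat v\;\cR[\Gamma(-w)\epsilon_m]\\
\Phi_mv&j_*\pi^*\gamma&\int_Z\gamma\,\Theta\,\hat v\;\cR[\Gamma(1-w)\epsilon_m]
\end{array}
\]
In the first row, the residue at $w=0$ accounts for splitting off the term constant in $\xi$.

In the first two rows, $\cR$ equals the integral along $\re w=\frac12$ divided by $2\pi\ii$. This integral converges absolutely because $\arg y$ is small, and it is $O(|y|^{-1/2})$. This proves the lemma for $i=\bullet$.

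For the last two rows, put $y_m=e^{-\pi\ii(2m+1)}y$, so that $(r-1)y_m^{1/(r-1)}=u_m/z$. By the reflection formula, $\cR$ is $\pm2\pi\ii$ times the Meijer function
\[
G^{r,0}_{1,r}(y_m)=\sum\operatorname{Res}\ y_m^{-w}\,\frac{\prod_l\Gamma(w+\delta_l)}{\Gamma(w+\lambda)},
\]
with $\lambda=1$ in the third row and $\lambda=0$ in the fourth. Barnes' expansion \cite[\S5.7]{Luk} gives
\[
G^{r,0}_{1,r}(y_m)=\frac{(2\pi)^{(r-2)/2}}{\sqrt{r-1}}\;e^{-u_m/z}\;y_m^{(\sum\delta_l-\lambda+1-r/2)/(r-1)}\,\bigl(1+O(z)\bigr).
\]
It holds in closed subsectors of $|\arg y_m|<(r-\frac12)\pi$, locally uniformly in $\delta$. Our choices of $I$ and $\theta$ place $y_m$ in this range. Finally,
\[
y_m^{c_1(N)/(r-1)}=e^{-h_m}z^{-c_1(N)},\qquad c_1(W)|_Z=c_1(Z)+c_1(N).
\]
Substituting gives both claims for $i=m$.
\end{proof}

We now move away from $b=0$. Let $\Psi^\theta$ be the Laplace transform, along a short segment in direction $\theta$, of the Borel transform of the Gevrey series $\Psi$. It is holomorphic in $b$ and has asymptotic expansion $\Psi$. It intertwines the connections, in all variables, up to errors $O(e^{-\eta/|z|})$ for some $\eta>0$.

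Choose $\varepsilon>0$ with $10\varepsilon$ smaller than $\eta$ and than all gaps $|c_i-c_l|$. Let $\Sol$ and $\Sol_i$ be the spaces of solutions of the $z$-equations of $\tW$ and $V_i$ at $b$. For small $b$, the growth rates in $\Sol_i$ lie within $\varepsilon$ of $c_i$.

\begin{lemma}\label{lPerturb}
For small $b$ there is an isomorphism $\Sigma_b\colon\bigoplus_i\Sol_i\to\Sol$, holomorphic in $b$, such that
\[
\Psi^\theta\Sigma_b(s')-s'=O(e^{(c_i-2\varepsilon)/|z|})\qquad\text{for }s'\in\Sol_i,
\]
locally uniformly in $b$. In particular $\Sigma_b$ preserves growth rates.
\end{lemma}

\begin{proof}
Put $\sigma=1/|z|$. The gauge transformation $\Psi^\theta$ turns the equation of $\tW$ into the direct sum of the equations of the $V_l$, plus a perturbation $R=O(\sigma^Ce^{-\eta\sigma})$. For small $b$ and large $\sigma,\sigma'$, the propagator $Y_l(\sigma,\sigma')$ of the $l$-th summand has norm at most $Ce^{c_l(\sigma-\sigma')+\varepsilon|\sigma-\sigma'|}$. Consider the equation
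\[
\psi(\sigma)=s'(\sigma)+\sum_{c_l<c_i}\int_{\sigma_0}^\sigma Y_l(\sigma,\sigma')(R\psi)_l\,d\sigma'-\sum_{c_l\geq c_i}\int_\sigma^\infty Y_l(\sigma,\sigma')(R\psi)_l\,d\sigma' .
\]
For large $\sigma_0$, the right side is a contraction for the norm $\sup_{\sigma\geq\sigma_0}e^{-(c_i+\varepsilon)\sigma}\|\psi\|$, uniformly in $b$. Its fixed point solves the perturbed system and is holomorphic in $b$. The integrals are $O(e^{(c_i-2\varepsilon)\sigma})$.

Set $\Sigma_b(s')=(\Psi^\theta)^{-1}\psi$. This preserves growth rates on each summand. The rates of different summands are distinct, so $\Sigma_b$ is injective, hence bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tBlowup}]
Let $F_i\subset\Sol$ consist of the solutions of growth rate at most $c_i+2\varepsilon$. Let $\kappa_i\colon F_i\to\Sol_i$ be the $i$-th component of $\Sigma_b^{-1}$. Its kernel is the preceding step of this coarse filtration, and it identifies the Stokes filtration on the quotient with that of $V_i$. We show that $F_i$ and $\kappa_i$ come from \eqref{eOrlov}.

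\smallskip
\emph{Step 1: the point $b=0$.} Let $s\in F_l$ and write $\kappa_l(s)=s_l^\circ(v')$. By Theorem \ref{tIritani}(2), the pairing $(s,e_l\gamma)$ has the same asymptotic expansion as $(s_l^\circ(v'),\Psi_l^\circ(-z)e_l\gamma)$. By Theorem \ref{tIritani}(3), this is a fixed nonzero multiple of the right side of \eqref{eLeading} for $(l,v')$. Indeed, $z^{\mu}e^{-h_l/z}z^{-\mu}=e^{-h_l}$, and every term of higher degree in $f_l^\circ$ or $\Psi_l^\circ$ contributes a positive power of $z$.

The integrals in \eqref{eLeading} are polynomials in $\log z$, and as $\gamma$ varies they determine $v'$. Now take $s=s^\circ(\Phi_iv)$. The second claim of Lemma \ref{lAsymp} shows that $s\in F_i$. The first claim shows that $\kappa_i(s)$ is a fixed nonzero multiple of $s_i^\circ(v)$. So in the frames $\bar s_0$, after rescaling $\kappa_i$,
\begin{equation}\label{eKappa}
F_i=\bigoplus_{c_l\leq c_i}\Phi_lH(V_l)_\C,\qquad \kappa_i(\Phi_iv)=v .
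\end{equation}

\smallskip
\emph{Step 2: nearby points.} Let $t\neq0$, and use the flat frames $s$. By \eqref{eLocConst}, $F_i$ is locally constant. So is $\kappa_i$. To see this, let $s\in F_i$ be flat in $b$, and put $s'=\kappa_i(s)$. The covariant $b$-derivatives of $s'$ lie in $\Sol_i$, by flatness of the connection. They have growth rate at most $c_i-2\varepsilon$, by Lemma \ref{lPerturb}, Cauchy's estimates and the approximate intertwining property of $\Psi^\theta$. Hence they vanish.

By \eqref{eFrames}, the graph of $\kappa_i$ in the frames $\bar s_b$ is therefore $t^{-\omega/2\pi\ii}\Lambda$, for a constant subspace $\Lambda\subset H(\tW)_\C\oplus H(V_i)_\C$. By Lemma \ref{lPerturb} this graph is holomorphic at $t=0$. In particular it is single valued, so $e^{\omega}\Lambda=\Lambda$. As $\omega$ is nilpotent, $\Lambda$ is stable under $\omega$, and the graph is constant. Thus \eqref{eKappa} holds in the flat frames for all small $b$ with $t\neq0$.

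\smallskip
\emph{Step 3: lattices.} By Lemma \ref{lMutation}, each $F_i$ is spanned by an admissible sublattice, and $\kappa_i$ identifies the corresponding subquotient with the $\bG$-lattice $K(V_i)$. Hence the Stokes filtration of $\tW$ at $x+p^*\omega\log t$ is integral if and only if those of all $V_i$ at $f_i+\omega\log t$ are. In that case its graded pieces are theirs.

Fix a small $t\neq0$. Then $x\mapsto f(t,x)$ is locally biholomorphic, and by equivariance so is its restriction to invariant classes. In either setting we can choose $x$, and then perturb $\theta$, so that all points and directions involved are generic. The theorem follows.
\end{proof}

\section{Atoms of surfaces and of cubic fourfolds}\label{sCubics}

\begin{proposition}\label{pSurfaces}
Projective spaces and all varieties of dimension at most two are good. Moreover:
\begin{enumerate}
\item each of their absolute atoms has rank one, or is $K(C)$ for a connected curve $C$ of positive genus, or is $K(S)$ for a connected surface $S$ with nef canonical class;
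\item each of their atoms with a nonzero part of Hodge type $(1,-1)$ is $K(S)$, for a $G$-surface $S$ over $k$ with nef canonical class whose geometric components are permuted transitively by $G\times\Gal(\bar k/k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For goodness and (1) we work with connected varieties over $\C$. The space $\bP^n$ is convergent \cite{IriC}. At $\tau=0$ its eigenvalues are distinct, and the Stokes filtration is split by a full exceptional collection \cite[\S5]{GGI}. So $\bP^n$ is good, with atoms of rank one.

For a curve or surface with nef canonical class, all genus zero invariants with $\beta\neq0$ vanish for dimension reasons. There is then a single eigenvalue, and the whole lattice is the only atom.

For $C\times\bP^1$ with $C$ of positive genus, only the class of a fibre $\bP^1$ contributes. The quantum ring is free of rank two over the local ring $H(C)_\C$, so there are at most two eigenvalues. At $\tau=0$ the connection is the tensor product of those of the factors. So this surface is good, with two atoms $K(C)$.

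Every surface is birational to one of those considered. Theorem \ref{tBlowup} now gives goodness and (1).

For (2), a generic invariant $\tau_0$ separates the eigenvalues of different orbits of components. So we may consider a single orbit, necessarily of surfaces with $p_g>0$. Their $(-1)$-curves are disjoint, and can be contracted together, equivariantly and over $k$. Repeating this, we reach a minimal model $S$. Its only atom is $K(S)$, and the blow-ups add only atoms of type $(0,0)$.
\end{proof}

\begin{corollary}\label{cFactor}
Let $W,W'$ be $G$-birational fourfolds with $W$ good. Then $W'$ is good, and $\At(W)-\At(W')$ is an integral combination of atoms of $G$-varieties of dimension at most two. The same holds for absolute atoms.
\end{corollary}

\begin{proof}
Weak factorisation holds over $k$ and equivariantly, with projective intermediate varieties and smooth invariant centres \cite{AKMW,AbT}. We may take the centres equidimensional and of dimension at most two. Apply Theorem \ref{tBlowup} and Proposition \ref{pSurfaces} to each step.
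\end{proof}

\begin{proposition}\label{pCubic}
Every $G$-cubic fourfold $X$ is good. Its atoms are $\tH(X)$ and three lattices of rank one.
\end{proposition}

\begin{proof}
A smooth complex cubic fourfold $X_0$ containing two disjoint planes is rational, hence good by Corollary \ref{cFactor}. By deformation invariance $X$ is good, and it has the same absolute atoms as $X_0$.

Since $X$ is Fano, the dimension constraint shows that $0\in U(X)$. At $\tau=0$ the eigenvalue $0$ has multiplicity $24$, and there are three simple nonzero eigenvalues. By the theorem of Sanda and Shamoto for Fano complete intersections \cite{SaSh}, the Stokes decomposition at $\tau=0$ corresponds under the Gamma class to a mutation of $\langle\cA_X,\cO,\cO(1),\cO(2)\rangle$. Mutations through invariant classes and twists by $\cO(1)$ are $\bG$-equivariant isometries. So the graded piece for the eigenvalue $0$ is $\tH(X)$.

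It remains to show that this eigenvalue does not split at nearby points of $U(X)$. At a nearby generic point, the Stokes filtration induces a filtration of $\tH(X)$ by admissible sublattices. As $\chi$ is symmetric, $\tH(X)$ is then an orthogonal sum of absolute atoms of $X_0$.

By Corollary \ref{cFactor}, these atoms appear in the list of Proposition \ref{pSurfaces}(1). They are even, symmetric and unimodular, which excludes rank one and $K(C)$. The form on $K(S)$ is symmetric only if $K_S$ is numerically trivial, and even only if $\chi(\cO_S)$ is even. So $S$ is a K3, abelian or bielliptic surface. In the last two cases the form has as many positive as negative directions. Since $\tH(X)$ has signature $(20,4)$, one summand comes from a K3 surface. That summand has rank $24$, so it is the only one.

Thus $\tau=0$ is generic in $U(X)$, and therefore in $U(X)^\bG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMukai}]
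Suppose that $X$ is $G$-birational to $\bP^4$, or to a cubic $Y$ with $\tH(Y)\not\simeq\tH(X)$. By Proposition \ref{pCubic} and Corollary \ref{cFactor}, $\tH(X)$ is an atom of a $G$-variety of dimension at most two.

Its part of type $(1,-1)$ is one-dimensional. By Proposition \ref{pSurfaces}(2), $\tH(X)\simeq K(S)$ for a geometrically connected minimal $G$-surface $S$ over $k$ with $p_g=1$. The form is symmetric, so $K_S$ is numerically trivial. The rank is $24$, so $S$ is a K3 surface. In case (1), the same argument applies to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
Any of the maps or equivalences in question descends, together with the varieties and the actions, to a finitely generated subfield of $k$. The cubic $X$ is still minimal over that subfield. So we may assume $k\subset\C$.

For a K3 surface $S$ over $k$ with a $G$-action, the classes of $\cO_S$, of a point and of an invariant polarisation are independent and $\bG$-invariant. But $\tH(X)^\bG$ has rank two, so $\tH(X)\not\simeq\tH(S)$. By Theorem \ref{tMukai}(2), $X$ is not $G$-birational to $\bP^4$.

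Clearly (2) implies (1), (3) and (4). We show that each of these three gives a $\bG$-equivariant isometry
\begin{equation}\label{eIsom}
H^4(X_\C,\Z(2))_{\mathrm{prim}}\simeq H^4(Y_\C,\Z(2))_{\mathrm{prim}} .
\end{equation}

Under (1), Theorem \ref{tMukai} gives $\tH(X)\simeq\tH(Y)$. Under (3) the kernel gives such an isomorphism, since its Chern character is an invariant algebraic class. In both cases $\tH(Y)^\bG$ has rank two, so it spans the same space as $A_2(-1)$. Taking orthogonal complements and using \eqref{ePrim} gives \eqref{eIsom}.

Under (4), the birational map induces an equivariant Hodge isometry between the lattices $H^2(F(X)_\C,\Z(1))$ and $H^2(F(Y)_\C,\Z(1))$. The incidence correspondence identifies the complement of the Pl\"ucker class with the primitive cohomology of the cubic, up to the sign of the form \cite{BD}. So the invariant classes have rank one for $F(X)$, hence also for $F(Y)$. They are spanned by the Pl\"ucker classes, and taking complements gives \eqref{eIsom}.

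The discriminant group of the primitive lattice is $\Z/3$. After a change of sign, \eqref{eIsom} therefore extends to an isometry of $H^4$ preserving $h^2$. By the strong Torelli theorem \cite{Voi,Zhe}, it is induced by a unique isomorphism $\varphi\colon X_\C\to Y_\C$. The scheme of isomorphisms is finite, so $\varphi$ is defined over $\bar k$. Every conjugate of $\varphi$ under $G\times\Gal(\bar k/k)$ induces the same map on $\ell$-adic cohomology, and hence equals $\varphi$. Thus $\varphi$ is $G$-equivariant and defined over $k$.
\end{proof}

\section{Examples of minimal cubic fourfolds}\label{sExamples}

In this section $G$ is trivial, and $\zeta$ is a primitive cube root of unity. We begin with the analogue of Segre's criterion for diagonal cubic surfaces.

\begin{corollary}
Let $a_0,\dots,a_5\in k^*$. Suppose that $a_{i_0}a_{i_1}a_{i_2}/(a_{i_3}a_{i_4}a_{i_5})$ is not a cube in $k$ for any ordering of the six indices. Then the cubic $\sum a_ix_i^3=0$ is irrational over $k$, and every smooth cubic fourfold birational to it is isomorphic to it.
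\end{corollary}

\begin{proof}
The algebraic classes on the Fermat cubic fourfold are spanned by planes defined over $\Q(\zeta)$. Under $\mu_3^6$, the primitive ones split into the twenty characters obtained by permuting $(1,1,1,-1,-1,-1)$ \cite{Ran}. The given cubic is a Kummer twist of the Fermat cubic. So $\Gal(\bar k/k(\zeta))$ acts on these twenty lines by the Kummer characters of the quotients in the statement. An element of $k$ that is not a cube remains so in $k(\zeta)$. Hence the cubic is minimal, and Theorem \ref{tMain} applies.
\end{proof}

For instance, $x_0^3+\dots+x_4^3+2x_5^3=0$ is irrational over $\Q$, although it contains a line over $\Q$ and becomes rational over $\Q(\sqrt[3]2)$.

\begin{example}
Let $k$ be a purely transcendental extension of $\Q$ and put $k'=k(\sqrt[3]2)$. Consider
\[
X:\quad\det M+N_{k'/k}(L)=0 ,
\]
where $M$ is a $3\times3$ matrix of linear forms over $k$ and $L$ is a linear form over $k'$. We take the coefficients, written in the basis $1,\sqrt[3]2,\sqrt[3]4$ in the case of $L$, to be algebraically independent. Over $\bar k$ the norm factors as $L_1L_2L_3$, and $X$ becomes a generic non-syzygetic cubic in the sense of \cite{BBM}.

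Identifying $k'$ with its dual by the trace form, we see that the Gale dual $X'$ is defined over $k$. By \cite{BBM}, the cubics $X$ and $X'$ are geometrically birational Fourier--Mukai partners, and they are not isomorphic. The primitive algebraic lattice of $X_{\bar k}$ is spanned by three classes $[T_i]-h^2$ with sum zero, where $T_i\subset\{L_i=0\}$ is a cubic scroll \cite[\S3]{BBM}. The Galois group permutes these classes transitively, so $X$ is minimal. Hence $X$ and $X'$ are not birational over $k$, although their transcendental lattices are Hodge isometric.
\end{example}

\begin{proof}[Proof of Corollary \ref{cStable}]
Define $X_1$ by the same equation with $p$ replaced by $1$. The Jacobian criterion shows that $X_p$ is smooth over $\Z[1/6p]$, and that $X_1$ is smooth over $\Z[1/6]$.

\emph{Stable rationality.} Consider the cubic surface over $K_0=\Q(a,\beta)$ with affine equation
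\[
(x_4-2a)x_1^2+3(x_4+2a)x_2^2+3a^2x_4-x_4^3+\beta=0 .
\]
Contracting its line $x_4=0$ at infinity gives a quartic del Pezzo surface with a $K_0$-point. The formulas in the proof of \cite[Prop.~5.1]{TZ} show that its Picard group is split by adjoining the roots of $x^3-3a^2x-\beta$ and $\sqrt{3a(2a^3-\beta)}$. This extension has degree at most $12$. By the same proof, the Galois image is the group $I_1\simeq\Z/2\times S_3$ after the base change $\beta=1+b^3$. It is therefore $I_1$ over $K_0$ as well.

A quartic del Pezzo surface with a rational point and Galois image $I_1$ is stably rational \cite[Cor.~4.3]{TZ}. Now set $x_5=1$, $a=x_3$ and $\beta=1+px_0^3$. The function field of $X_p$ is that of our surface over $\Q(x_0,x_3)\supset K_0$. So $X_p$ is stably rational over $\Q$.

\emph{Irrationality.} The cubic $X_p$ is the twist of $X_1$ by the Kummer class of $p$, for the automorphism $x_0\mapsto\zeta x_0$. The cohomology of $X_1$ is unramified at $p$, for $\ell\neq p$. So some element of the inertia group at $p$ acts on $H^4(X_p)$ as this automorphism. The quotient by the automorphism is $\bP^4$, so it fixes no nonzero primitive class. Thus $X_p$ is minimal, and it is irrational by Theorem \ref{tMain}.

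Finally, let $p'\geq5$ be another prime. The Galois action on algebraic classes is ramified at $p$ for $X_p$ and unramified at $p$ for $X_{p'}$. So the two cubics are not isomorphic, and by Theorem \ref{tMain} they are not birational.
\end{proof}

This argument uses the Galois action and says nothing about the irrationality of $X_p$ over $\C$.

\begin{question}
Is there a smooth complex cubic fourfold that is stably rational but not rational? Does the Segre--Manin theorem hold for minimal cubic hypersurfaces of every even dimension?
\end{question}

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[AbT]{AbT} D.~Abramovich, M.~Temkin, \emph{Functorial factorization of birational maps for qe schemes in characteristic 0}, Algebra Number Theory 13 (2019).

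\bibitem[AT]{AT} N.~Addington, R.~Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. 163 (2014).

\bibitem[BD]{BD} A.~Beauville, R.~Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris 301 (1985).

\bibitem[BBM]{BBM} C.~B\"ohning, H.-C.~Graf von Bothmer, L.~Marquand, \emph{Fourier--Mukai partners of non-syzygetic cubic fourfolds and Gale duality}, arXiv preprint, May 2025.

\bibitem[BFM]{BFM} C.~Brooke, S.~Frei, L.~Marquand, \emph{Cubic fourfolds with birational Fano varieties of lines}, arXiv preprint, 2024.

\bibitem[Bro]{Bro} J.~Brown, \emph{Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. (2014).

\bibitem[CKK]{CKK} L.~F.~Cavenaghi, L.~Katzarkov, M.~Kontsevich, \emph{Atoms meet symbols}, arXiv:2509.15831.

\bibitem[CG]{CG} T.~Coates, A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

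\bibitem[Cop]{Cop} W.~A.~Coppel, \emph{Stability and asymptotic behavior of differential equations}, Heath, 1965.

\bibitem[Fay]{Fay} A.~Fay, \emph{Equivariant irrationality of very general symmetric Verra fourfolds}, arXiv:2605.30439.

\bibitem[GGI]{GGI} S.~Galkin, V.~Golyshev, H.~Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).

\bibitem[Gu\'e]{Gue} J.~Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.

\bibitem[Huy]{Huy} D.~Huybrechts, \emph{The geometry of cubic hypersurfaces}, Cambridge Univ. Press, 2023.

\bibitem[Ir1]{IriC} H.~Iritani, \emph{Convergence of quantum cohomology by quantum Lefschetz}, J. Reine Angew. Math. 610 (2007).

\bibitem[Ir2]{IriI} H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

\bibitem[Ir3]{IriT} H.~Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne--Mumford stacks}, arXiv:1906.00801.

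\bibitem[Ir4]{IriG} H.~Iritani, \emph{Gamma classes and quantum cohomology}, arXiv:2307.15938.

\bibitem[Ir5]{IriB} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[Ir6]{IriN} H.~Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.

\bibitem[JS]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Luk]{Luk} Y.~L.~Luke, \emph{The special functions and their approximations}, vol.~I, Academic Press, 1969.

\bibitem[Man]{Man} Yu.~I.~Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[OAI]{OAI} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, September 2026, github.com/openai/math.

\bibitem[Orl]{Orl} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

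\bibitem[Ram]{Ram} J.-P.~Ramis, \emph{Th\'eor\`emes d'indices Gevrey pour les \'equations diff\'erentielles ordinaires}, Mem. Amer. Math. Soc. 48 (1984).

\bibitem[Ran]{Ran} Z.~Ran, \emph{Cycles on Fermat hypersurfaces}, Compositio Math. 42 (1980).

\bibitem[SaSh]{SaSh} F.~Sanda, Y.~Shamoto, \emph{An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70 (2020), arXiv:1705.05989.

\bibitem[ShSh]{ShSh} Y.~Shen, M.~Shoemaker, \emph{Quantum spectrum and Gamma structure for standard flips}, arXiv:2502.08762.

\bibitem[TZ]{TZ} Yu.~Tschinkel, Z.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Voi]{Voi} C.~Voisin, \emph{Th\'eor\`eme de Torelli pour les cubiques de $\bP^5$}, Invent. Math. 86 (1986); erratum, 172 (2008).

\bibitem[Zhe]{Zhe} Z.~Zheng, \emph{Orbifold aspects of certain occult period maps}, Nagoya Math. J. 243 (2021).

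\bibitem[Zuc]{Zuc} S.~Zucker, \emph{The Hodge conjecture for cubic fourfolds}, Compositio Math. 34 (1977).

\end{thebibliography}

\end{document}
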